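\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,parskip,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*),leftmargin=2.5em}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem{Conjecture}[Definition]{Conjecture}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\md}{md}

\title{Finsler structure and rigidity of metric surfaces\\ with unique geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
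Uniqueness of shortest paths is the metric substitute for the absence of conjugate points, and it underlies Busemann's synthetic approach to Finsler geometry. We show that on a surface this property alone produces a Finsler structure. Every length metric on a surface with locally unique geodesics, in particular every two-dimensional Busemann $G$-space, is locally a uniform limit of smooth Finsler metrics without conjugate points. Moreover, it has locally finite area, is rectifiable, and has a normed tangent plane almost everywhere. We deduce that the rigidity theorems of E.~Hopf for tori without conjugate points and of L.~Green for Wiedersehen spheres hold for arbitrary length metrics whose tangent planes are almost everywhere Euclidean. No differentiability, curvature bound or non-branching condition is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

A complete Riemannian or Finsler manifold has no conjugate points precisely when any two points of its universal cover are joined by a unique shortest path. In this form the condition makes sense for every length space. Its local version is the main feature of the $G$-spaces of Busemann \cite{Bus}, which were designed to capture Finsler geometry without calculus.

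It is an old question how far such a space can be from a Finsler manifold. Positive answers are known under additional assumptions, such as a regularity axiom for the distance function \cite{Pog90}, an upper curvature bound \cite{Ber} or, in recent work of Fujioka and Gu \cite{FG}, semiconcavity or semiconvexity conditions. When the geodesics are the straight lines of the plane, Pogorelov's solution of Hilbert's fourth problem \cite{Pog79} shows that the metric is a limit of smooth Finsler metrics with the same geodesics. Burago and Ivanov \cite[Problem 6]{BI13} asked whether polyhedral Finsler manifolds with locally unique geodesics can be approximated by Finsler manifolds without conjugate points. Without additional assumptions little seems to be known even in dimension two. Busemann proved that two-dimensional $G$-spaces are topological surfaces, but we are not aware of an earlier proof that their Hausdorff dimension is two.

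A second question concerns rigidity. E.~Hopf \cite{Hopf} proved that a Riemannian two-torus without conjugate points is flat, and Green \cite{Green} proved that a Riemannian Wiedersehen sphere is round. Hopf's theorem was extended to all dimensions by Burago and Ivanov \cite{BI94} and to Riemannian polyhedra by Lebedeva \cite{Leb}. The hypotheses and conclusions of these theorems only involve distances, whereas the proofs use the geodesic flow and its Liouville measure. Neither is available for a merely continuous Riemannian metric, whose geodesics may branch and need not be differentiable.

We answer both questions in dimension two. Let $X$ be a surface with a length metric whose geodesics are locally unique. We show that $X$ is locally a uniform limit of smooth Finsler metrics without conjugate points, and globally so if $X$ is complete and uniquely geodesic (Theorem \ref{thm:approx}). In the sense of locally uniform convergence, this extends Pogorelov's approximation theorem to arbitrary systems of geodesics and settles the problem of Burago and Ivanov for planes with reversible metrics. We then show that $X$ has locally finite Hausdorff $2$-measure, is rectifiable, and has a normed plane as its tangent cone at almost every point (Theorem \ref{thm:structure}). Finally, if almost all of these normed planes are Euclidean, then the theorems of Hopf and Green hold for $X$ (Theorems \ref{thm:hopf} and \ref{thm:green}).

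Our starting point is a Crofton formula. Such formulas go back, in the nonsmooth setting, to Ambartzumian \cite{Amb} and Alexander \cite{Ale}, and one was proved for Busemann convex surfaces in \cite{CCN}. We obtain ours from boundary distances, in the manner of Otal \cite{Otal}. We replace the Crofton measure by finitely many curves, embed these in a smooth family of curves, and mollify. Related constructions are the wall systems of \cite{Cos}, the topological extension of arrangements in \cite{GPWZ}, and the Finsler metrics associated with smooth families of curves in \cite{AB}. Area is estimated by counting pairs of crossing geodesics, as in classical integral geometry (cf.\ \cite{Cro}). The rigidity proofs end with the conformal averaging argument of Loewner and Pu \cite{Pu}. This argument was applied to smooth metrics without conjugate points in \cite{CF}, and systolic inequalities for length surfaces have recently been obtained in \cite{IMV}.

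The paper is organized as follows. In Subsection \ref{sub:discs} we construct convex neighborhoods, in Subsection \ref{sub:cuts} we prove the Crofton formula together with a consequence of the Borsuk--Ulam theorem, and in Subsection \ref{sub:quoted} we state the results that we quote. The approximation theorem is proved in Subsection \ref{sub:approx} and the structure theorem in Subsection \ref{sub:area}. Subsection \ref{sub:santalo} contains a sharp area estimate, which we apply to tori in Subsection \ref{sub:hopf} and to spheres in Subsection \ref{sub:green}. Examples follow in Subsection \ref{sub:examples}, and Section \ref{sec:outlook} lists what remains open.

\section{Preliminary notions and tools}

\subsection{Surfaces with unique geodesics}\label{sub:discs}

A \emph{surface} is a connected topological $2$-manifold without boundary, equipped with a length metric $d$ that induces its topology. A \emph{geodesic} is a shortest path, and $[x,y]$ denotes a geodesic from $x$ to $y$. A set is \emph{convex} if it contains every geodesic between two of its points. Finsler metrics are reversible, smooth off the zero section, and strongly convex. The Hausdorff measure $\Ha^2$ is normalized to agree with Lebesgue measure on $\R^2$. A closed curve in a topological plane \emph{encloses} a point if it misses the point and has non-zero winding number around it. We use the Jordan--Schoenflies theorem without comment.

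\begin{Definition}[Unique geodesics]
A surface $X$ has \emph{locally unique geodesics} if every point has a neighborhood in which any two points are joined by exactly one geodesic of $X$. A complete surface has \emph{no conjugate points} if its universal cover is uniquely geodesic.
\end{Definition}

Two-dimensional $G$-spaces are surfaces with locally unique geodesics \cite{Bus}. Unlike Busemann, we allow geodesics to branch. Wherever geodesics are unique and closed balls are compact, geodesics depend continuously on their endpoints, and two geodesics intersect in a connected set. Sliding along the geodesics to a point $x$ then contracts every ball around $x$, and every convex set containing $x$, within itself.

\begin{Definition}[Simple discs]
Let $D$ be a geodesic space homeomorphic to the closed disc, with rectifiable boundary circle $\partial D$ and interior $D^\circ$. A \emph{chord} is a geodesic with both endpoints on $\partial D$. We call $D$ a \emph{simple disc} if every geodesic is contained in a chord, and each point of $D^\circ$ is joined to each point of $D$ by a unique geodesic.
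\end{Definition}

Two boundary points may thus be joined by several geodesics, as in a hemisphere. By contractibility, we have the following observation.

\begin{Remark}[Enclosed points]\label{rem:enclose}
If a convex subset of a simple disc meets $D^\circ$ and contains a closed curve, then it contains all points enclosed by that curve. If $D$ is uniquely geodesic, this holds for all convex subsets.
\end{Remark}

The next lemma is a standard homological argument.

\begin{Lemma}[Extension of geodesics]\label{lem:extend}
Let $x$ be a point of a length space homeomorphic to a $2$-manifold, possibly with boundary. Suppose that the closed ball $\overline B_R(x)$ is compact and that each of its points is joined to $x$ by a unique geodesic. Then every geodesic $[x,y]$ with $0<d(x,y)<R$ extends beyond $y$ to a geodesic which has length $R$ or ends on the boundary.
\end{Lemma}

\begin{proof}
Among the points $z\in\overline B_R(x)$ with $y\in[x,z]$, choose one farthest from $x$. Suppose that $z$ lies in the open ball $B=B_R(x)$. No geodesic from $x$ to another point of $B$ passes through $z$, so both $B$ and $B\setminus\{z\}$ are contractible. Hence $H_2(B,B\setminus\{z\})=0$, and $z$ is a boundary point.
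\end{proof}

In particular, a uniquely geodesic disc with rectifiable boundary is simple.

\begin{Lemma}[Convex neighborhoods]\label{lem:nbhd}
In a surface $X$ with locally unique geodesics, every point lies in the interior of a convex, uniquely geodesic, simple disc. If $X$ is complete and uniquely geodesic, then so does every compact set.
\end{Lemma}

\begin{proof}
We first find a compact convex neighborhood $Y$ of a given point $o$. Choose $r>0$ such that $\overline B_{20r}(o)$ is compact, lies in an open topological disc, and has unique geodesics between its points. Let $V$ be a Jordan domain with $o\in V$ and $\overline V\subset B_r(o)$, and put $B=B_{2r}(o)$. Let $\sigma\subset B_{20r}(o)$ be a geodesic with both endpoints outside $B$. Since $B$ is contractible, the intersection number mod $2$ with $\sigma$ divides $B\setminus\sigma$ into two open sets, the \emph{sides} of $\sigma$.

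Given $y\in\partial V$, use Lemma \ref{lem:extend} to extend $[o,y]$ to such a geodesic $\gamma$. Choose $p,q$ on different sides of $\gamma$, so close to the midpoint of $[o,y]$ that $[p,q]$ meets $\gamma$ only strictly between $o$ and $y$. Extend $[p,q]$ to such a geodesic $\sigma$. The set $\sigma\cap\gamma$ is connected and contains neither $p$ nor $q$, so it lies in $[p,q]$. The two arcs cross along this set, so $o$ and $y$ lie on different sides of $\sigma$.

By compactness, $\partial V$ is covered by finitely many sides $S_i$ of geodesics $\sigma_i$, with $o\notin\overline{S_i}$. Put $Y=\overline V\setminus\bigcup S_i$. A geodesic with endpoints in $Y$ lies in $B$ and meets $\sigma_i$ in a connected set, so it avoids $S_i$. It therefore avoids $\partial V$ and stays in $Y$. Thus $Y$ is convex.

For the first assertion, let $U$ be a sufficiently small open ball around $o$. For the second, note that $X$ is contractible and hence a plane, put $Y=X$, and let $U$ be an open ball containing the compact set. In both cases some geodesic polygon in $Y\setminus U$ encloses $U$. A curve of length $\ell$ which encloses $U$ stays within distance $\ell$ of $U$ in the second case, because balls are contractible. So in both cases the Arzel\`a--Ascoli theorem gives a shortest closed curve in $Y\setminus U$ enclosing $U$. A locally connected plane continuum that separates two points contains a Jordan curve which separates them. We may therefore take the minimizer to be a Jordan curve. It bounds a closed disc $D\supset U$, and $D\subset Y$ since $Y$ is contractible.

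Suppose that a geodesic between points of $D$ leaves $D$. Then it has a subarc $\beta\subset Y$ which meets $D$ exactly in its endpoints. Together with one of the two arcs of $\partial D$ between these endpoints, $\beta$ bounds a disc containing $D$. By uniqueness, the other arc is strictly longer than $\beta$. This contradicts minimality, so $D$ is convex.
\end{proof}

\subsection{Convex cuts}\label{sub:cuts}

Let $D$ be a simple disc, and parametrize $\partial D$ by arclength $s\in\R/L\Z$. Put
\[
f_x(s)=d(x,s),\qquad \varphi_s(x)=\limsup_{h\downarrow0}\frac{f_x(s+h)-f_x(s)}{h}\in[-1,1].
\]
We equip $\Omega=\partial D\times[-1,1]$ with the measure $\lambda=\frac14\,ds\,dt$, of total mass $L/2$. An element $\omega=(s,t)$ is called a \emph{cut}. Its \emph{halves} are $H^+_\omega=\{\varphi_s>t\}$ and $H^-_\omega=D\setminus H^+_\omega$, and it \emph{separates} two points if they lie in different halves.

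\begin{Proposition}[Crofton formula]\label{prop:crofton}
Both halves of every cut are convex, and
\begin{equation}\label{eq:crofton}
d(x,y)=\lambda\{\omega:\omega\text{ separates }x\text{ and }y\}\qquad\text{for all }x,y\in D.
\end{equation}
\end{Proposition}

\begin{proof}
Let $a,x,y,b$ lie in this order on a chord from $a$ to $b$, with $x\ne y$. The function $g=f_x-f_y$ satisfies $g(a)=-d(x,y)$ and $g(b)=d(x,y)$. We claim that it is non-decreasing along both boundary arcs from $a$ to $b$. If $s$ precedes $s'$ on such an arc, we have to show that
\begin{equation}\label{eq:monge}
d(x,s)+d(y,s')\le d(x,s')+d(y,s).
\end{equation}
The paths $[a,x]\cup[x,s']$ and $[s,y]\cup[y,b]$ have interlaced endpoints, so they meet. The parts $[a,x]$ and $[y,b]$ of the chord are disjoint. If $[x,s']$ meets $[s,y]$, then \eqref{eq:monge} follows from the triangle inequality at a common point. If $[a,x]$ meets $[s,y]$ at $w$, then
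\[
d(x,s)\le d(x,w)+d(w,s)=d(y,s)-d(x,y),
\]
and adding $d(y,s')\le d(x,y)+d(x,s')$ gives \eqref{eq:monge}. The remaining case is symmetric.

It follows that $\varphi_s(x)\ge\varphi_s(y)$ for $s$ in the positively oriented half-open arc from $a$ to $b$, and that $\varphi_s(x)\le\varphi_s(y)$ for all other $s$. So every $\varphi_s$ is monotone along every chord, which gives convexity. Since $g$ is Lipschitz, the right-hand side of \eqref{eq:crofton} equals $\frac14\int|g'|\,ds=d(x,y)$.
\end{proof}

Given four points $q_{++},q_{+-},q_{--},q_{-+}$ of $D^\circ$, join them cyclically by geodesics, and then join $q_{++}$ to all points of the resulting quadrilateral. We call the union of these geodesics the \emph{square} spanned by the four points.

\begin{Definition}[Crossing]
Two cuts $\omega,\omega'$ \emph{cross in} a set $A\subset D$ if there are points $q_{\alpha\beta}\in H^\alpha_\omega\cap H^\beta_{\omega'}\cap D^\circ$, for $\alpha,\beta\in\{+,-\}$, which span a square contained in $A$.
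\end{Definition}

\begin{Lemma}[Cuts cross only once]\label{lem:once}
Two cuts cannot cross in each of two disjoint sets.
\end{Lemma}

\begin{proof}
Suppose that $\omega,\omega'$ cross in disjoint sets $A^+$ and $A^-$, with points $q^\pm_{\alpha\beta}$. We map the boundary of $[-1,1]^3$ to $D$. Send the vertex $(\alpha1,\beta1,\pm1)$ to $q^\pm_{\alpha\beta}$ and the edges to geodesics. Fill in each face by the geodesics from one of its vertices, using $q^\pm_{++}$ for the top and bottom faces. By convexity, the three pairs of opposite faces are mapped into $H^\pm_\omega$, $H^\pm_{\omega'}$ and $A^\pm$. Hence no two antipodal points have the same image. Since $D$ embeds in $\R^2$, this contradicts the Borsuk--Ulam theorem.
\end{proof}

\subsection{Some results on packings and on metric surfaces}\label{sub:quoted}

A family of subsets of $\Omega$ has \emph{VC-dimension at most two} if there is no three-element subset of $\Omega$ on which it induces all eight subsets.

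\begin{Theorem}[Haussler {\cite[Cor.~1]{Hau}}]\label{thm:haussler}
There is an absolute constant $C$ with the following property. Let $0<\eps\le1$, and consider a family of measurable subsets of a probability space, of VC-dimension at most two, whose pairwise symmetric differences have measure at least $\eps$. Then the family has at most $C\eps^{-2}$ members.
\end{Theorem}

We refer to \cite{HKST} for the Sobolev spaces $N^{1,2}$ and for weak upper gradients. A map $h\in N^{1,2}_{\rm loc}$ from a Riemannian surface to a metric space is Lipschitz on each of countably many measurable sets which cover almost all of its domain. At almost every $z$ it has an approximate metric differential $\md_zh$. This is a seminorm, and its maximum on unit vectors is the minimal weak upper gradient $g_h(z)$; see \cite{HKST,LW}.

\begin{Theorem}[Ntalampekos--Romney {\cite[Thm.~1.3 and Sec.~1.2]{NR}}]\label{thm:NR}
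Let $X$ be a surface on which $\Ha^2$ is locally finite. There are a complete Riemannian surface $Z$ of constant curvature and a continuous proper surjection $h\colon Z\to X$ with connected fibers, which is a uniform limit of homeomorphisms, lies in $N^{1,2}_{\rm loc}$, and satisfies $g_h^2\le\frac4\pi J_h$ almost everywhere. Here $J_h$ is the Radon--Nikodym derivative of $E\mapsto\Ha^2(h(E))$.
\end{Theorem}

A metric space is \emph{rectifiable} if, up to an $\Ha^2$-null set, it is covered by countably many Lipschitz images of subsets of $\R^2$.

\begin{Theorem}[Kirchheim {\cite[Thm.~9]{Kir}}]\label{thm:kirchheim}
Let $X$ be rectifiable with locally finite $\Ha^2$. At almost every $x$ one has $\Ha^2(B_r(x))/\pi r^2\to1$ as $r\to0$. Moreover, there are a normed plane $V$, a set $A\ni x$ with $\Ha^2(B_r(x)\setminus A)=o(r^2)$, and a map $A\to V$ which is $(1+o(1))$-bi-Lipschitz on $A\cap B_r(x)$.
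\end{Theorem}

We also use the area formula for Lipschitz maps into metric spaces from \cite{Kir}.

\section{Unique geodesics imply a Finsler structure}

\subsection{Approximation by smooth Finsler metrics}\label{sub:approx}

The goal of this subsection is the following theorem.

\begin{Theorem}[Finsler approximation]\label{thm:approx}
Let $X$ be a surface with locally unique geodesics.
\begin{enumerate}
\item Every point has a neighborhood $U$, topologically embedded in $\R^2$, such that $d_{F_n}\to d$ uniformly on $U\times U$ for some complete Finsler metrics $F_n$ on $\R^2$ without conjugate points.
\item If $X$ is complete and uniquely geodesic, and is identified with $\R^2$ by any homeomorphism, then the $F_n$ can be chosen so that $d_{F_n}\to d$ locally uniformly on $X\times X$.
\end{enumerate}
\end{Theorem}

We begin with finitely many curves. By an \emph{arrangement} we mean a finite family of smooth properly embedded lines $c_i\subset\R^2$ which agree outside a compact set with pairwise non-parallel straight lines, and any two of which meet exactly once, transversally.

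\begin{Proposition}[Smoothing an arrangement]\label{prop:arrangement}
Let $(c_i)$ be an arrangement with weights $w_i>0$. For $\delta>0$ there are complete Finsler metrics $F_\delta$ on $\R^2$ without conjugate points and functions $\kappa_{i,\delta}\colon\R^2\times\R^2\to[0,1]$ with the following properties as $\delta\to0$.
\begin{enumerate}
\item $d_{F_\delta}-\sum_iw_i\kappa_{i,\delta}\to0$ locally uniformly.
\item If $C$ is compact and disjoint from $c_i$, then for small $\delta$ and all $x,y\in C$, the value $\kappa_{i,\delta}(x,y)$ is $1$ if $c_i$ separates $x$ from $y$, and $0$ otherwise.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write $e_\theta=(\cos\theta,\sin\theta)$. Orient $c_i$ so that its direction at infinity is $e_{\theta_i}$ with $\theta_i\in[0,\pi)$. Let $\alpha_i$ be its continuous tangent angle, starting at $\theta_i$. Closing up by a large circular arc and applying the Umlaufsatz shows that a piecewise smooth properly embedded line with straight ends has total turning in $[-\pi,\pi]$. Hence $\alpha_i=\theta_i$ on both ends of $c_i$.

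Suppose that $\theta_i<\theta_j$. The crossing of $c_i$ and $c_j$ has the same sign as that of the straight lines, so the angle $\beta$ from $c_i$ to $c_j$ lies in $(0,\pi)$. The curve which follows $c_i$ up to the crossing and then follows $c_j$ is embedded, so its total turning is $\theta_j-\theta_i$. This turning also equals $(\alpha_i-\theta_i)+\beta+(\theta_j-\alpha_j)$, evaluated at the crossing. Therefore
\begin{equation}\label{eq:order}
0<\alpha_j-\alpha_i<\pi\qquad\text{at }c_i\cap c_j.
\end{equation}
We claim that there is a smooth function $\alpha\colon\R^2\times\R\to\R$ with
\[
\partial_\theta\alpha>0,\qquad\alpha(x,\theta+\pi)=\alpha(x,\theta)+\pi,\qquad\alpha(\cdot,\theta_i)=\alpha_i\text{ on }c_i,
\]
and with $\alpha(x,\theta)=\theta$ for $x$ outside a large round disc. Indeed, by \eqref{eq:order} the three displayed conditions can be met near each point $x$. They are convex conditions, so a partition of unity in $x$ proves the claim.

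The vector fields $V_\theta=e_{\alpha(\cdot,\theta)}$ have no zeros. By the Poincar\'e--Bendixson theorem, each trajectory of $V_\theta$ comes from infinity along a straight line $\{\det(e_\theta,\cdot)=u\}$, and leaves to infinity again. Let $u_\theta(x)$ be the value of $u$ for the trajectory through $x$. This function is smooth in $(x,\theta)$, we have $du_\theta\ne0$, and its level sets are the trajectories of $V_\theta$. In particular, $c_i=\{u_{\theta_i}=u_i\}$ for some $u_i\in\R$. Two of the fields $V_\theta$ are either everywhere transverse or equal up to sign. Hence every $u_\theta$ is monotone along every trajectory of every $V_{\theta'}$.

Let $m_{i,\delta}$ be a smooth probability density on $(\R/2\pi\Z)\times\R$ supported in the $\delta$-ball around $(\theta_i,u_i)$. Put $m=\delta+\sum_iw_im_{i,\delta}$ and
\[
F_\delta(x,v)=\int_0^{2\pi}m(\theta,u_\theta(x))\,|du_\theta(v)|\,d\theta.
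\]
Taking $\alpha$ as the variable of integration gives $F_\delta(x,v)=\int_0^{2\pi}a(x,\alpha)|\det(e_\alpha,v)|\,d\alpha$ with $a$ smooth and positive. Thus $f(\psi)=F_\delta(x,e_\psi)$ is smooth in $(x,\psi)$ and satisfies $f+f''=2a(x,\psi)+2a(x,\psi+\pi)>0$. So $F_\delta$ is a Finsler metric.

Let $S(x,y)$ be the set of pairs $(\theta,u)$ such that $u$ lies between $u_\theta(x)$ and $u_\theta(y)$. Every curve from $x$ to $y$ has length at least $\int_{S(x,y)}m$, and by monotonicity equality holds along trajectories. So all trajectories are minimizing. There is one through every point in every direction, so they are all the geodesics, and $F_\delta$ has no conjugate points. For large $|x|$ we have $u_\theta(x)=\det(e_\theta,x)$ whenever $\langle x,e_\theta\rangle\le0$. Since $m\ge\delta$, this gives $d_{F_\delta}(0,x)\to\infty$ as $|x|\to\infty$, so $F_\delta$ is complete. Any two points therefore lie on a trajectory, and $d_{F_\delta}(x,y)=\int_{S(x,y)}m$. The functions $\kappa_{i,\delta}(x,y)=\int_{S(x,y)}m_{i,\delta}$ have the required properties.
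\end{proof}

To apply this, we represent cuts by curves. A chord $[a,b]$ of a simple disc, with $a\neq b$, forms a closed curve with each of the two boundary arcs between $a$ and $b$. Every point of $D^\circ\setminus[a,b]$ is enclosed by exactly one of these curves, and this defines the two \emph{sides} of the chord. Call a cut \emph{proper} if it separates two points of $D^\circ$.

\begin{Lemma}[Cuts and chords]\label{lem:chords}
Let $D$ be a uniquely geodesic simple disc. Every proper cut has an associated chord whose two sides lie in the two halves of the cut. For $x\in D^\circ$, the proper cuts whose chords meet $B_r(x)$ lie in a measurable set $N(x,r)$ with $\lambda(N(x,r))\to0$ as $r\to0$.
\end{Lemma}

\begin{proof}
A convex set containing $\partial D$ contains all chords and equals $D$. So both halves of a proper cut meet $\partial D$. Geodesics with interlaced endpoints intersect, so the halves meet $\partial D$ in complementary intervals, with endpoints $a$ and $b$, say. Approximate $a$ and $b$ from within one of these intervals by $a'$ and $b'$. The curve formed by $[a',b']$ and the subinterval between $a'$ and $b'$ lies in the corresponding half. By Remark \ref{rem:enclose} and passage to the limit, this half contains the corresponding side of $[a,b]$. If $a=b$, the same argument puts all of $D^\circ$ in one half, which is excluded.

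Fix a countable dense set $Q\subset D^\circ$. For $r$ so small that $B_r(x)\subset D^\circ$, let $N(x,r)$ consist of the cuts which separate two points of $Q\cap B_r(x)$. Since the ball is open and connected, these are exactly the proper cuts whose chords meet it. We must therefore show that the cuts whose chords contain $x$ form a null set.

For such a cut, choose $q\in Q$ on the side that belongs to the half not containing $x$. For fixed $q$, the cuts separating $x$ from all other points of $[q,x]$ form a null set by \eqref{eq:crofton}. So we may assume that a terminal segment of $[q,x]$ lies in the same half as $x$. Now $[q,x]$ meets the chord in a connected set containing $x$, and its remaining part lies on the side of $q$. Hence that terminal segment lies on the chord.

It thus suffices to consider the cuts whose chords contain one of countably many non-degenerate geodesics $J\subset D^\circ$. Chords are geodesics, so all chords containing $J$ coincide with $J$ in a fixed ball around its midpoint. All the corresponding cuts therefore separate two points $y^+,y^-$ chosen close to this midpoint on the two local sides of $J$. Their measure is at most $d(y^+,y^-)$, which is arbitrarily small.
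\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
By Lemma \ref{lem:nbhd}, it suffices to approximate $d$ uniformly on $K\times K$, where $K\subset D^\circ$ is compact and $D$ is a uniquely geodesic simple disc, topologically embedded in $\R^2$. Fix $\eps>0$. Cover $K$ by finitely many closed balls $B_j=\overline B_{r_j}(x_j)$ with $r_j<\eps$, $B_{2r_j}(x_j)\subset D^\circ$ and $\lambda(N(x_j,2r_j))<\eps$.

Divide the proper cuts into finitely many measurable classes, according to which of the sets $N(x_j,2r_j)$ contain them and which halves contain the points $x_j$. Choose one cut from each class of positive measure, and let its weight $w_i$ be the measure of the class. The chosen cuts that separate $x_j$ from $x_k$ have total weight $d(x_j,x_k)$. For each $j$, those whose chords meet $B_j$ have total weight less than $\eps$.

We turn the chosen chords into an arrangement. Prolong each of them at both ends, outside $D$, to a large round circle, using arcs which are disjoint except possibly at their initial points. The resulting paths have pairwise connected intersections, so their union is a finite plane graph. Take a thin regular neighborhood of this graph, made of a disc for each vertex and a band for each edge. Represent each path by an arc with the same endpoints which runs through the corresponding discs and bands in order. Choose these arcs in general position and with the least possible number of crossings.

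If two arcs crossed twice, both crossings would lie over the common subpath. Exchanging the subarcs between the crossings, resolving the two crossings and deleting any loops would then reduce the number of crossings. So two arcs cross once if their endpoints are interlaced, and are disjoint otherwise. Continue each arc outside the circle along the straight line through its endpoints. After a small perturbation, these straight lines are pairwise non-parallel and the curves are smooth and transverse. Two of the straight lines meet outside the circle exactly when their endpoints are not interlaced, so we obtain an arrangement $(c_i)$.

If the neighborhood is thin enough, then whenever a chord misses $B_j$, so does $c_i$, and $B_j$ lies on corresponding sides of the two curves. Proposition \ref{prop:arrangement} now gives $|d_{F_\delta}(x,y)-d(x_j,x_k)|\le3\eps$ for small $\delta$ and all $x\in B_j$, $y\in B_k$. Hence $|d_{F_\delta}-d|\le5\eps$ on $K\times K$.
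\end{proof}

\subsection{Area and tangent planes}\label{sub:area}

We now turn to the infinitesimal structure of $X$ itself.

\begin{Theorem}[Finsler structure almost everywhere]\label{thm:structure}
Let $X$ be a surface with locally unique geodesics.
\begin{enumerate}
\item $\Ha^2$ is locally finite and positive on non-empty open sets. In particular, $X$ has Hausdorff dimension two.
\item $X$ is rectifiable.
\item For $\Ha^2$-almost every $x$, the spaces $(X,d/r,x)$ converge to a normed plane in the pointed Gromov--Hausdorff sense as $r\to0$.
\end{enumerate}
\end{Theorem}

The main step is an isoperimetric inequality with a universal constant.

\begin{Proposition}[Quadratic isoperimetric inequality]\label{prop:iso}
There is an absolute constant $C_0$ such that every simple disc satisfies $\Ha^2(D)\le C_0L^2$. Moreover, the set enclosed by a closed curve of length $\ell$ in $D^\circ$ has measure at most $C_0\ell^2$.
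\end{Proposition}

\begin{proof}
The sets $R_x=\{\omega:x\in H^+_\omega\}$, for $x\in D^\circ$, form a family of VC-dimension at most two. Otherwise there would be three cuts such that all eight intersections of their halves meet $D^\circ$. The first two would then cross in both halves of the third, contrary to Lemma \ref{lem:once}.

Let $A\subset D^\circ$, and suppose that all cuts which separate points of $A$ lie in a set $\Omega'$ of measure $\mu$. By \eqref{eq:crofton}, $d(x,y)$ is the measure of the symmetric difference of $R_x\cap\Omega'$ and $R_y\cap\Omega'$ for $x,y\in A$. By Theorem \ref{thm:haussler}, an $r$-separated subset of $A$ has at most $C\mu^2/r^2$ elements for $r\le\mu$. Letting $r\to0$ gives $\Ha^2(A)\le\pi C\mu^2$, which is also trivially true if $\mu=0$. The choice $\Omega'=\Omega$ proves the first assertion, since $\Ha^2(\partial D)=0$.

For the second, let $A$ be a compact subset of the enclosed set. It is also enclosed by a sufficiently fine inscribed geodesic polygon. By Remark \ref{rem:enclose}, a cut which separates points of $A$ separates two vertices of this polygon, and hence at least two pairs of consecutive vertices. By \eqref{eq:crofton}, the cuts with the latter property have measure at most $\ell/2$.
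\end{proof}

Theorem \ref{thm:NR} is now applicable. The use of an isoperimetric inequality to control a Sobolev parametrization is familiar from \cite{LW}.

\begin{Lemma}[Lusin's property]\label{lem:lusin}
If $X$ has locally unique geodesics, then the map $h$ of Theorem \ref{thm:NR} sends null sets to $\Ha^2$-null sets.
\end{Lemma}

\begin{proof}
We may work in a coordinate patch of $Z$ which is mapped into the interior of a convex simple disc. Let $T$ be a closed coordinate square in this patch. Since $h$ is a uniform limit of homeomorphisms, each point of $h(T)\setminus h(\partial T)$ is enclosed by $h|_{\partial T}$. Hence $\Ha^2(h(T))\le C_0\,\mathrm{length}(h|_{\partial T})^2$.

By Fubini's theorem and the Cauchy--Schwarz inequality, applied to the concentric squares between $T$ and its double $2T$, we obtain $\Ha^2(h(T))\le C_1\int_{2T}g_h^2$ whenever $2T$ lies in the patch. Every open subset $O$ of the patch is a union of Whitney squares whose doubles lie in $O$ and have bounded overlap. Therefore $\Ha^2(h(O))\le C_2\int_Og_h^2$, and the lemma follows.
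\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Local finiteness follows from Lemma \ref{lem:nbhd} and Proposition \ref{prop:iso}. The surjection $h$ is Lipschitz on countably many sets which cover almost all of $Z$, so Lemma \ref{lem:lusin} gives (ii).

Next we bound the measure of balls from below. Let $r$ be small, locally uniformly in $y\in X$. By Lemma \ref{lem:extend}, there is a geodesic $\gamma\colon[-r,r]\to X$ with $\gamma(0)=y$. For $t<r$, the ball $B_t(y)$ is a contractible, relatively compact domain in a topological plane, so its boundary is connected. This boundary contains $\gamma(\pm t)$ and therefore has $\Ha^1$-measure at least $2t$. Eilenberg's coarea inequality yields
\begin{equation}\label{eq:lower}
\Ha^2(B_r(y))\ge\frac\pi4\int_0^r2t\,dt=\frac\pi4r^2,
\end{equation}
which completes the proof of (i).

Finally, let $x$, $A$ and $V$ be as in Theorem \ref{thm:kirchheim}. By \eqref{eq:lower}, the set $A\cap B_r(x)$ is $o(r)$-dense in $B_r(x)$. Its image in $V$ lies in a ball of radius $(1+o(1))r$ and has Hausdorff measure $(1+o(1))\pi r^2$, so it is $o(r)$-dense in that ball. This proves (iii).
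\end{proof}

\section{Euclidean tangent planes imply rigidity}

\subsection{A sharp area estimate}\label{sub:santalo}

Theorem \ref{thm:structure} allows us to single out the Riemannian case without reference to coordinates.

\begin{Definition}[Infinitesimally Euclidean surfaces]
A surface with locally unique geodesics is \emph{infinitesimally Euclidean} if the normed plane in Theorem \ref{thm:structure}(iii) is Euclidean at $\Ha^2$-almost every point.
\end{Definition}

Conditions of this kind appear in \cite{LW} and are studied for general metric surfaces in \cite{LS}. The following is a standard consequence of Theorem \ref{thm:NR} and Lemma \ref{lem:lusin}.

\begin{Lemma}[Conformal parametrization]\label{lem:conformal}
Let $X$ be a closed, infinitesimally Euclidean surface. There are a closed surface $Z$ of constant curvature and a surjection $h\colon Z\to X$, which is a uniform limit of homeomorphisms and has a weak upper gradient $\rho$ with $\int_Z\rho^2=\Ha^2(X)$.
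\end{Lemma}

\begin{proof}
Start with the map of Theorem \ref{thm:NR}. By Lemma \ref{lem:lusin} and the area formula, almost all of its fibers are finite. Being connected, they are single points. So $J_h$ is the Jacobian of $\md h$, and its integral is $\Ha^2(X)$.

Almost everywhere on $\{J_h=0\}$ we have $\md h=0$. For almost every $z$ with $J_h(z)>0$, the tangent cone at $h(z)$ is Euclidean, again by the area formula, and it contains an isometric copy of $(T_zZ,\md_zh)$. Thus $\md_zh$ is a Euclidean norm, of eccentricity at most $4/\pi$. By the measurable Riemann mapping theorem and uniformization, we may precompose $h$ with a quasiconformal homeomorphism, changing the metric of constant curvature, so that $\md h=\rho\,|\cdot|$ almost everywhere. This preserves the Sobolev class and the integral of the Jacobian, which is now $\rho^2$.
\end{proof}

We next express the measure of crossing pairs by distances. Let $D$ be a simple disc. A cyclic sequence $P=(x_0,\dots,x_{m-1})$ in $D^\circ$ is \emph{triangular} if it consists of the vertices of a geodesic triangle and further points on its sides, in their natural order. A cut \emph{uses the gap} $i$ if it separates $x_i$ from $x_{i+1}$. By convexity it uses at most one gap on each side, so it uses either no gap or exactly two.

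Let $\chi_i$ be the indicator of $x_i\in H^+_\omega$. By \eqref{eq:crofton} we have $d(x_i,x_j)=\int(\chi_i-\chi_j)^2\,d\lambda$. For $i\ne j$, the cuts using both gaps $i$ and $j$ therefore have measure
\begin{align*}
w_{ij}&=-\int(\chi_{i+1}-\chi_i)(\chi_{j+1}-\chi_j)\,d\lambda\\
&=\tfrac12\bigl(d(x_i,x_j)+d(x_{i+1},x_{j+1})-d(x_i,x_{j+1})-d(x_{i+1},x_j)\bigr).
\end{align*}
Call two cuts \emph{interlaced on} $P$ if they use four distinct gaps which alternate. The ordered pairs of such cuts have $\lambda\otimes\lambda$-measure
\[
I(P)=2\sum_{i<j<k<l}w_{ik}w_{jl},
\]
a quadratic polynomial in the distances between the points of $P$. The pairs which use a common gap have measure at most $\sum_id(x_i,x_{i+1})^2$.

\begin{Remark}[Normed planes]\label{rem:normed}
Every norm on $\R^2$ has the form $\|v\|=\int_{S^1}|\langle\xi,v\rangle|\,d\nu(\xi)$. Its dual unit ball $B^*=\int[-\xi,\xi]\,d\nu(\xi)$ has Lebesgue measure $|B^*|=2\iint|\det(\xi,\eta)|\,d\nu\,d\nu$. The half-planes $\{\langle\xi,\cdot\rangle>t\}$, with the measure $d\nu\,dt$, satisfy \eqref{eq:crofton}, and the pairs whose boundary lines cross inside a straight triangle $\Delta$ have measure $\frac12|B^*||\Delta|$. The computation above applies to these half-planes. So if $P_N$ divides each side of $\Delta$ into $N$ equal parts, then
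\[
I(P_N)\to\tfrac12|B^*||\Delta|\qquad\text{as }N\to\infty.
\]
For the Euclidean norm, the limit is $\frac\pi2|\Delta|$.
\end{Remark}

\begin{Proposition}[Santal\'o inequality]\label{prop:santalo}
Let $D$ be a simple disc, isometrically embedded in an infinitesimally Euclidean surface, and let $U\subset D^\circ$ be open. If a measurable set $E\subset\Omega\times\Omega$ contains all pairs of cuts which cross in $U$, then
\[
\Ha^2(U)\le\frac2\pi\,(\lambda\otimes\lambda)(E).
\]
In particular, $\Ha^2(D)\le L^2/2\pi$.
\end{Proposition}

\begin{proof}
Fix $\eps>0$. By Remark \ref{rem:normed}, there are finitely many disjoint closed triangles $\Delta^a$ in the open Euclidean unit disc, with triangular sequences $P^a$ on their boundaries, such that $\sum_aI(P^a)>(1-\eps)\pi^2/2$.

Let $x\in U$ be a point with Euclidean tangent cone and with $\Ha^2(B_r(x))/\pi r^2\to1$. For small $r$, choose points of $(D,d/r)$ which converge to the vertices of the $\Delta^a$ as $r\to0$. Join them by geodesics and subdivide these in the same ratios as for $P^a$. This gives triangular sequences $P^a_r$. Let $A^a_r$ be the union of all squares spanned by points of $P^a_r$. Limits of geodesics are Euclidean segments, so $P^a_r$ converges to $P^a$, and all limit points of $A^a_r$ lie in $\Delta^a$. For small $r$, the sets $A^a_r$ are therefore disjoint and contained in $B_r(x)$, and $r^{-2}I(P^a_r)\to I(P^a)$.

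Two cuts which are interlaced on $P^a_r$ cross in $A^a_r$. By Lemma \ref{lem:once}, this happens for at most one $a$. Hence, for all small $r$, there is a measurable set of pairs which cross in $B_r(x)$ and have total measure
\[
\sum_aI(P^a_r)\ge(1-\eps)\frac\pi2\,\Ha^2(\overline B_r(x)).
\]
Since $\Ha^2$ has density one almost everywhere, it is asymptotically doubling, and the Vitali covering theorem applies \cite[Sec.~3.4]{HKST}. So almost all of $U$ is covered by countably many disjoint closed balls of this kind contained in $U$. The associated sets of pairs lie in $E$, and they are disjoint by Lemma \ref{lem:once}. Summing and letting $\eps\to0$ proves the inequality. For the last assertion take $U=D^\circ$ and $E=\Omega\times\Omega$.
\end{proof}

\subsection{Tori without conjugate points}\label{sub:hopf}

\begin{Theorem}[Hopf rigidity for length metrics]\label{thm:hopf}
Let $X$ be a surface without conjugate points which is homeomorphic to the torus. If $X$ is infinitesimally Euclidean, then it is isometric to a flat torus.
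\end{Theorem}

Let $h\colon Z=\R^2/\Lambda\to X$ and $\rho$ be as in Lemma \ref{lem:conformal}. Since $h$ is homotopic to a homeomorphism, we may identify $\Lambda$ with the deck group of the universal cover $\widetilde X$ and lift $h$ to an equivariant map $\tilde h\colon\R^2\to\widetilde X$. We write the action as $x\mapsto x+k$. The following lemma is due to Busemann \cite{Bus} for $G$-spaces. We include the argument to show that branching does no harm.

\begin{Lemma}[Constant displacement]\label{lem:displacement}
There is a norm on $\R^2$ such that $d(x,x+k)=\|k\|$ for all $x\in\widetilde X$ and $k\in\Lambda$.
\end{Lemma}

\begin{proof}
For $k\ne0$, the $\Lambda$-invariant function $d(x,x+k)$ has a minimum $m(k)$ and a maximum $M(k)$. Let $x$ realize the maximum. By Lemma \ref{lem:extend}, we can extend $[x,x+k]$ to a geodesic $[x,z]$ of length $2M(k)$. The point $y=z-k$ satisfies $d(x,y)=M(k)$ and $d(y,z)\le M(k)$. It is therefore the midpoint of $[x,z]$, so $z=x+2k$ and $M(2k)\ge2M(k)$.

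On the other hand, $M(nk)\le n\,m(k)+2\diam X$. Taking $n=2^j\to\infty$ gives $M(k)=m(k)=:\|k\|$. This function is symmetric and subadditive, and it satisfies $\|2k\|=2\|k\|$. So it is homogeneous and extends to a seminorm on $\R^2$. The seminorm is a norm because the orbit map is a quasi-isometry.
\end{proof}

\begin{Proposition}[Area of the torus]\label{prop:torusarea}
If $B^*$ is the dual unit ball of this norm, then
\[
\Ha^2(X)\le\frac1\pi|B^*|\,\mathrm{area}(Z).
\]
\end{Proposition}

\begin{proof}
Let $k_1,k_2$ be a basis of $\Lambda$, and let $\Delta$ be the triangle with vertices $0,k_1,k_2$, so that $|\Delta|=\frac12\mathrm{area}(Z)$. Fix $o\in\widetilde X$. Let $P$ be the sequence of the $3N$ points $o+k$, where $k$ runs through the lattice points on $\partial(N\Delta)$. By Lemma \ref{lem:displacement}, these points lie in order on a geodesic triangle $T$, and their mutual distances are those of the normed plane. Choose a convex simple disc containing $T$ in its interior. By Remark \ref{rem:normed},
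\[
I(P)=N^2\bigl(\tfrac12|B^*||\Delta|+o(1)\bigr),
\]
and the pairs of cuts which use a common gap have measure $O(N)$.

Let $U$ be the set enclosed by $T$. Under an equivariant homeomorphism $\widetilde X\cong\R^2$, the parametrized curve $T$ stays at a distance from $\partial(N\Delta)$ which is bounded independently of $N$. Hence $U$ contains $N^2/2-O(N)$ disjoint fundamental domains.

We claim that two cuts $\omega,\omega'$ which cross in $U$ are interlaced on $P$ or use a common gap. By Remark \ref{rem:enclose}, each of them uses two gaps. Suppose that the four gaps are distinct and do not alternate. After renaming the halves, $H^-_\omega\cap P$ and $H^-_{\omega'}\cap P$ are disjoint cyclic intervals, which are separated from each other by points $p,q\in P$ lying in neither. By convexity, one arc of $T$ between $p$ and $q$ lies in $H^+_\omega$, the other lies in $H^+_{\omega'}$, and $[p,q]$ lies in both. So $T$ is the sum of a closed curve in $H^+_\omega$ and a closed curve in $H^+_{\omega'}$. By Remark \ref{rem:enclose}, it encloses no point of $H^-_\omega\cap H^-_{\omega'}$. This contradicts the crossing in $U$ and proves the claim.

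Proposition \ref{prop:santalo} now gives
\[
\bigl(\tfrac12N^2-O(N)\bigr)\Ha^2(X)\le\frac2\pi\bigl(I(P)+O(N)\bigr),
\]
and we let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
Let $\bar\rho$ be the mean value of $\rho$. For $k\in\Lambda$ and almost every $z\in\R^2$,
\[
\|k\|=d(\tilde h(z),\tilde h(z+k))\le|k|\int_0^1\rho(z+tk)\,dt.
\]
Averaging over $z$ gives $\|k\|\le\bar\rho\,|k|$. Hence $B^*$ lies in the Euclidean disc of radius $\bar\rho$, and
\[
\int_Z\rho^2=\Ha^2(X)\le\frac1\pi|B^*|\,\mathrm{area}(Z)\le\bar\rho^{\,2}\,\mathrm{area}(Z)\le\int_Z\rho^2.
\]
Equality holds throughout. So $\rho=\bar\rho$ almost everywhere and $\|\cdot\|=\bar\rho\,|\cdot|$. Rescale $Z$ so that $\bar\rho=1$. The continuous map $\tilde h$ is then $1$-Lipschitz, and it preserves the distance between $z$ and $z+k$ for all $z$ and $k$. It is therefore isometric on every line parallel to a lattice vector, and by density it preserves all distances. Being surjective and equivariant, it induces an isometry $Z\to X$.
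\end{proof}

\subsection{Wiedersehen spheres}\label{sub:green}

\begin{Definition}[Wiedersehen spheres]
A surface $X$ homeomorphic to $S^2$ is a \emph{Wiedersehen sphere} if for each $x$ there is a point $x'$ such that $d(x,y)+d(y,x')=\pi$ for all $y$, and $x$ is joined to every $y\ne x'$ by a unique geodesic.
\end{Definition}

For a smooth metric, this says that all geodesics from $x$ minimize up to length $\pi$ and then meet at $x'$.

\begin{Theorem}[Green rigidity for length metrics]\label{thm:green}
An infinitesimally Euclidean Wiedersehen sphere is isometric to the round unit sphere.
\end{Theorem}

\begin{proof}
The point $x'$ is the only point at distance $\pi$ from $x$, and $d(x',y')=\pi-d(x,y')=d(x,y)$. So $x\mapsto x'$ is an isometric involution without fixed points. For $y\ne x,x'$, the closed curve $[x,y]\cup[y,x']\cup[x',y']\cup[y',x]$ has length $2\pi$, and the involution shifts its parameter by $\pi$. It is therefore an isometrically embedded circle, which we call a \emph{great circle}. By uniqueness of geodesics, a great circle is determined by any two distinct non-antipodal points on it.

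Fix a great circle $\Gamma$. By Brouwer's fixed point theorem, the involution interchanges the two closed discs bounded by $\Gamma$. Every other great circle thus meets $\Gamma$ in exactly one antipodal pair and has one half in each disc. It follows that each of the two discs, with the restricted metric, is a simple disc with $L=2\pi$. By Proposition \ref{prop:santalo}, each has area at most $2\pi$. So the quotient of $X$ by the involution is an infinitesimally Euclidean projective plane of area at most $2\pi$.

Apply Lemma \ref{lem:conformal} to this quotient and lift to the unit sphere. We obtain a surjection $\tilde h\colon S^2\to X$ with $\tilde h(-z)=\tilde h(z)'$ and a weak upper gradient $\rho$ with $\int_{S^2}\rho^2\le4\pi$. The integral of $\rho$ over almost every half great circle of $S^2$ is at least $\pi$. Averaging gives $\int_{S^2}\rho\ge4\pi$. By the Cauchy--Schwarz inequality, $\rho=1$ almost everywhere, so $\tilde h$ is $1$-Lipschitz. Finally, for $z,w\in S^2$,
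\[
\pi=d(\tilde h(z),\tilde h(w))+d(\tilde h(w),\tilde h(-z))\le d_{S^2}(z,w)+d_{S^2}(w,-z)=\pi.
\]
Hence $\tilde h$ is an isometry.
\end{proof}

\subsection{Examples}\label{sub:examples}

Every tangent cone of a continuous Riemannian metric is Euclidean. Theorems \ref{thm:hopf} and \ref{thm:green} therefore hold for all continuous Riemannian metrics, whatever their modulus of continuity. They also hold for Alexandrov surfaces of bounded integral curvature, whose tangent cones are Euclidean almost everywhere (cf.\ \cite{Res}) but whose conformal factors may be unbounded. Some condition on the tangent planes is necessary in Theorem \ref{thm:hopf}, since the quotient of any strictly convex normed plane by a lattice has no conjugate points.

The conclusion of Theorem \ref{thm:structure} cannot be improved to a continuous Finsler structure, even for $G$-spaces. Let $\psi\colon\R\to\R$ be continuous and strictly increasing with $\psi'=0$ almost everywhere, and put
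\[
d(x,y)=|x-y|+|\psi(x_1)-\psi(y_1)|,\qquad x,y\in\R^2.
\]
The geodesics are exactly the straight segments, so this is a $G$-space. In the coordinates $t=x_1+\psi(x_1)$ and $x_2$, the metric is bi-Lipschitz to the Euclidean one. The derivative $dx_1/dt$ takes only the values $1$ and $0$ almost everywhere, each on a set of positive measure in every interval. The tangent norm is $\sqrt{dt^2+dx_2^2}$ in the first case and $|dt|+|dx_2|$ in the second. Thus every non-empty open set contains sets of positive area with either of these tangent planes. In particular, the tangent planes need not be uniquely geodesic.

\section{Conclusion \& outlook}\label{sec:outlook}

We have shown that a surface with locally unique geodesics is Finslerian in two senses: it is locally a limit of smooth Finsler metrics without conjugate points, and it has normed tangent planes almost everywhere. When these planes are Euclidean, the theorems of Hopf and Green need no further regularity.

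Our approximation is not equivariant, so it does not settle the problem of Burago and Ivanov for closed surfaces. We expect the following statement.

\begin{Conjecture}
Every length metric without conjugate points on a closed surface is a uniform limit of smooth Finsler metrics without conjugate points.
\end{Conjecture}

The difficulty is that the density $m$ in Proposition \ref{prop:arrangement} would have to be invariant under the deck group.

All our arguments are two-dimensional, since they rest on the fact that geodesics separate. We do not know whether Theorem \ref{thm:structure} has an analogue in higher dimensions, nor whether the flatness theorem of \cite{BI94} holds there for all continuous Riemannian metrics.

\end{document}
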